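\documentclass[a4paper,envcountsame]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\Gamma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\supp}{supp}
\newcommand{\runin}[1]{\vspace{0.1cm}\noindent{\bf #1.}}

\begin{document}

\title{A Dichotomy for Valued Constraint Satisfaction in the Value Oracle Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Kozik and Ochremiak proved that a finite core valued constraint language is
NP-hard if its positive clone has no Taylor operation. The remaining
languages are now known to be tractable. We show that this boundary moves
when the objective function is available only through its values, and we
determine the new boundary for all finite core finite-valued languages.

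If a language has a \emph{hiding gadget}, then minimization needs
exponentially many value queries, and it is NP-hard under randomized
reductions for objectives given by circuits. If it has none, a randomized
algorithm finds a minimizer in time polynomial in the size of the unseen
instance. Every such language without a Taylor operation has a gadget, and
so do some languages with one.

As a consequence, minimizing a $k$-submodular function takes exponentially
many queries for every $k\ge3$. We also give a deterministic
polynomial-time algorithm for minimizing submodular functions on powers of
an arbitrary finite lattice.
\end{abstract}

\section{Introduction}

The Valued Constraint Satisfaction Problem (VCSP) asks for the minimum of a
sum of cost functions, each applied to a few variables over a finite domain.
Fixing the set of permitted cost functions, called a \emph{language}, gives
problems as different as satisfiability, minimum cut and maximum cut. The
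algebraic approach explains their complexity through operations that combine
solutions: polymorphisms for decision problems~\cite{BJK} and weighted
polymorphisms for optimization~\cite{CCCJZ}.

Kozik and Ochremiak~\cite{KO} proved that a finite core language is NP-hard
whenever its positive clone has no Taylor operation, and conjectured that it
is tractable otherwise. The conjecture is now a theorem. Thapper and
\v{Z}ivn\'y~\cite{TZ} had settled the finite-valued case. Kolmogorov,
Krokhin and Rol\'inek~\cite{KKR} reduced the general case to the CSP
dichotomy, which was then proved by Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk}.

The algorithms behind this classification read the constraints. For the
best known tractable language this is unnecessary: a submodular set function
can be minimized in polynomial time from an oracle for its
values~\cite{GLS}. It is natural to ask how far this stronger form of
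tractability extends. It holds for bisubmodular functions~\cite{FI}, for
strongly tree-submodular functions on binary trees~\cite{Kol}, and for
submodular functions on powers of the pentagon~\cite{KL} and of
diamonds~\cite{Kui,FKMTT}. A recent preprint~\cite{Mod} treats modular
lattices and records the case of general lattices as open. The case of
$k$-submodular functions, $k\ge3$, was left open by Huber and
Kolmogorov~\cite{HK}; see also~\cite{KTZ}. The closest general result is due
to Brown-Cohen and Raghavendra~\cite{BR}. For functions with a
measure-preserving, transitive symmetric fractional polymorphism they give a
randomized algorithm with additive error $\varepsilon\|f\|_\infty$ that
makes polynomially many queries in $1/\varepsilon$ and the number of
variables.

We classify all finite core finite-valued languages in the oracle model.
The dividing line is a small configuration of binary cost functions, which
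we call a hiding gadget. With a gadget, an instance with $m$ constraints can
force $2^{\Omega(m)}$ queries, even if an additive error proportional to $m$
is allowed. Without a gadget, a minimizer can be found in randomized
polynomial time. The absence of a Taylor operation produces a gadget, so the
hardness conclusion of~\cite{KO} becomes unconditional in this model and
extends to strictly more languages. The classification also covers every
class of functions defined by finitely many idempotent weightings, and it
says exactly which of these classes admit a guarantee of the kind obtained
in~\cite{BR}. In particular, $k$-submodular minimization is exponentially
hard for $k\ge3$.

Our general algorithm is polynomial in the largest absolute value $M$ of the
integer-valued objective. This is polynomial time for instances as defined
in~\cite{KO}, where the constraints form a multiset. We do not know whether
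every language without a gadget admits an algorithm that is deterministic,
or polynomial in $\log M$. We obtain both properties for submodular
functions on powers of any fixed finite lattice.

Section~2 fixes the definitions. Section~3 describes the local structure of
a language and introduces hiding gadgets. Section~4 turns the absence of a
gadget into a way of sampling linear lower bounds on the objective.
Section~5 proves the dichotomy, compares it with the Taylor condition, and
treats $k$-submodular functions and lattices.

\section{Preliminaries}

\subsection{Languages and positive clones}

The domain $D$ is finite, with $|D|\ge2$. A \emph{cost function} is a map
$D^r\to\Q$ and a \emph{language} is a set of cost functions. Thus all our
languages are finite-valued. (If the $\{0,\infty\}$-valued constants are
allowed, an oracle can hide a single feasible point, and the problem is
trivially hard.) An \emph{instance} over a language $\G$ is a multiset of
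constraints, each a member of $\G$ applied to a tuple of variables. Its cost
is the sum of the constraints. Given a list of $n$ distinct variables, the
instance \emph{expresses} the $n$-ary function obtained by minimizing the
cost over all other variables.

A \emph{weighting} $\omega$ assigns rational weights with sum zero to the
$m$-ary operations on $D$, with negative weights only on projections. It
\emph{improves} $f$ if $\sum_g\omega(g)f(g(x^1,\dots,x^m))\le0$ for all
tuples $x^1,\dots,x^m$. In that case every operation of positive weight
preserves the set of minimizers of $f$. The weighting is \emph{idempotent}
if all operations of positive weight are.

The \emph{positive clone} $\Pol^+(\G)$ consists of the projections and the
operations that have positive weight in some weighting improving every
member of $\G$. The language is a \emph{core} if all unary operations in
$\Pol^+(\G)$ are bijections. A \emph{Taylor operation} is an idempotent
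operation $t$ that satisfies, for each argument position, an identity
$t(\dots)=t(\dots)$ in two variables whose sides differ at that position.
An idempotent commutative binary operation is an example.

\begin{proposition}[{Kozik and Ochremiak~\cite[Section 3]{KO}}]\label{KO}
Let $\G$ be a finite core. Then $\Pol^+(\G)$ is a clone, and its unary
operations form a group $G$ of permutations that preserve every member of
$\G$. Moreover, $\G$ expresses a function of variables $(t_d)_{d\in D}$
whose minimizers are exactly the tuples $(g(d))_{d\in D}$ with $g\in G$.
\end{proposition}

\subsection{Closed languages}

A language $\F$ is \emph{closed} if it contains the constant functions and
is closed under the following operations: sums; multiplication by
non-negative rationals; permuting, identifying and adding variables;
minimizing over a variable; and fixing a variable to an element of $D$. It
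is \emph{polyhedral} if its binary members are the rational points of a
rational polyhedral cone. We write $[\G]$ for the smallest closed language
containing $\G$.

The functions improved by a given finite set of idempotent weightings form a
closed polyhedral language. A second source of examples comes from the usual
indicator construction~\cite{CCCJZ}.

\begin{lemma}\label{poly}
If $\G$ is finite, then $[\G]$ is polyhedral.
\end{lemma}

\begin{proof}
Add to $\G$ the finitely many functions obtained by fixing variables. Up to
an additive constant, a binary $f\in[\G]$ is then expressed by an instance
with non-negative rational weights. Choose optimal extensions
$s_1,\dots,s_l$ of the $l=|D|^2$ arguments of $f$, and rename each variable
$v$ to $(s_1(v),\dots,s_l(v))$. The new instance has variable set $D^l$ and
still expresses $f$, with the projections as optimal extensions. There are
finitely many possible constraints on this variable set. The requirement
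that a choice of weights and a constant express $f$ in this way is a finite
homogeneous linear system in the weights, the constant and $f$. Project its
solution cone onto $f$. \qed
\end{proof}

\begin{theorem}[Thapper and \v{Z}ivn\'y~\cite{TZ}]\label{TZ}
Let $\G$ be a finite core. Either $\Pol^+(\G)$ contains a commutative binary
operation, or $[\G]$ contains a binary function whose minimizers are exactly
$(p,q)$ and $(q,p)$, for some $p\ne q$.
\end{theorem}

\runin{Notation}
We write $\Delta(A)$ for the set of probability distributions on $A$ and
$\delta_a$ for the point mass at $a$. For $u,\gamma\in\R^D$ put
$u(\gamma)=\sum_a\gamma(a)u(a)$. A function on $D^n$ is \emph{separable} if
it has the form $g(x)=g_0+\sum_ig_i(x_i)$. For $\mu\in\Delta(D)^n$ we then
put $g(\mu)=g_0+\sum_ig_i(\mu_i)$. The language is always fixed, and
implicit constants may depend on it.

\section{Arcs and hiding gadgets}

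Throughout Sections 3 and 4, $\F$ is a closed polyhedral language. Let
$U\subseteq\R^D$ be the polyhedral cone generated by its unary members.

\subsection{Arcs}

Fix an inclusion-minimal set $S\subseteq D$ on which every $u\in U$ attains
its minimum. Since variables can be fixed, any minimization of a member of
$\F$ over a variable can be restricted to $S$. For an $n$-ary $f\in\F$ let
$\Arg(f)$ be the non-empty set of minimizers of $f$ in $S^n$. Minimizing
over some variables projects this set onto the others.

By the minimality of $S$, each $a\in S$ has a unary $u_a\in\F$ with
$\Arg(u_a)=\{a\}$. We normalize these functions so that $u_a(a)=0$ and
$1\le u_a\le C_0$ on $S\setminus\{a\}$, where $C_0\ge1$ is a constant.

\begin{definition}
An \emph{arc} is an ordered pair $e=(p,q)$ of distinct elements such that
$\{p,q\}=\Arg(h)$ for some unary $h\in\F$. For an arc $e$, let $B_e$ be the
polyhedral cone generated by the pairs
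\[
 \bigl(b(p,\cdot),\,b(q,\cdot)\bigr)\in U\times U,
 \qquad b\in\F\text{ binary}.
\]
For $c\in D$, the \emph{neighbourhood} $N_e(c)$ consists of $c$ and of all
$a$ such that either $(c,a)=e$, or $\{(p,c),(q,a)\}=\Arg(h)$ for some binary
$h\in\F$.
\end{definition}

Two-element sets of minimizers also play a central role in~\cite{TZ}. Note
that $N_e(c)\subseteq S$ for $c\in S$. Combining $u_p$, $u_q$, a constant
and a large multiple of the unary function $h$ above, we obtain unary
members of $\F$ with any prescribed rational values at $p$ and $q$ and with
arbitrarily large values on the rest of $S$. In particular $B_e$ contains
all pairs of constant functions. It also contains $(u,u)$ for every
$u\in U$.

The next lemma is a step of the simplex method.

\begin{lemma}\label{descent}
Let $f\in\F$ be $n$-ary and let $w\in S^n$ satisfy $f(w)>\min f$. Then there
is $x\in S^n$ such that $\{w,x\}=\Arg(h)$ for some $h\in\F$, and
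\[
 f(w)-f(x)\ \ge\ \frac{f(w)-\min f}{C_0n}.
\]
Moreover, there is an arc $e$ with $x_i\in N_e(w_i)$ for all $i$.
\end{lemma}

\begin{proof}
Let $X=\{x\in S^n: f(x)<f(w)\}$. For $h\in\F$ and $x\in X$ put
\[
 r_h(x)=\frac{h(x)-h(w)}{f(w)-f(x)},
\]
and let $X_h$ be the set of minimizers of $r_h$ on $X$. If $\Arg(h)=\{w\}$
and $\lambda=\min r_h$, then $\lambda>0$ and
$\Arg(h+\lambda f)=\{w\}\cup X_h$.

Start with $h(y)=\sum_iu_{w_i}(y_i)$, which lies between $1$ and $C_0n$ on
$X$. Comparing $r_h(x)$ with the value of $r_h$ at a point of $\Arg(f)$
shows that every $x\in X_h$ satisfies the required inequality.

Suppose that $X_h$ contains distinct $x,x'$, say with $f(x)\le f(x')$. Take
$h'\in\F$ with $\Arg(h')=\{x'\}$. The number $h'(x')-h'(w)$ is negative and
smaller than $h'(x)-h'(w)$, so $r_{h'}(x')<r_{h'}(x)$. Hence, for a small
rational $\eta>0$, we have $\Arg(h+\eta h')=\{w\}$ and
$X_{h+\eta h'}\subseteq X_h\setminus\{x\}$. Repeating this leaves a single
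point $x$.

Finally, choose $j$ with $w_j\ne x_j$. Projecting $\{w,x\}$ onto coordinate
$j$ shows that $e=(w_j,x_j)$ is an arc. Projecting onto $(j,i)$ shows that
$x_i\in N_e(w_i)$. \qed
\end{proof}

\begin{lemma}\label{slices}
Let $f\in\F$ have arity $r+1$, and let $z,z'\in D^r$ satisfy
$z'_i\in N_e(z_i)$ for all $i$. Then $(f(z,\cdot),f(z',\cdot))\in B_e$.
\end{lemma}

\begin{proof}
Let $e=(p,q)$ and introduce a new variable $s$. If $z_i=z'_i$, fix the
$i$-th variable to this value. If $(z_i,z'_i)=e$, identify it with $s$.
Otherwise take $h_i\in\F$ with minimum $0$ and
$\Arg(h_i)=\{(p,z_i),(q,z'_i)\}$, and add $Kh_i$ applied to $s$ and the
$i$-th variable. Now minimize over the variables of this third kind. For
large $K$ the resulting binary function $b$ has $b(p,\cdot)=f(z,\cdot)$ and
$b(q,\cdot)=f(z',\cdot)$. \qed
\end{proof}

\subsection{Hiding gadgets}

\begin{definition}\label{gadget}
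A \emph{hiding gadget} consists of an arc $e$ and rational pairs
$(u,v_1),\dots,(u,v_k)\in B_e$ with a common first component, such that
\[
 \min v_j<\min u\ \text{ for every }j,
 \qquad
 \frac1k\sum_{j=1}^k v_j(y)>u(y)\ \text{ for every }y\in D.
\]
\end{definition}

So each $v_j$ has a better minimum than $u$, while their average is worse
than $u$ everywhere. The following form is easier to verify.

\begin{lemma}\label{weak}
Suppose that rational pairs $(u,v_j)\in B_e$ and a rational probability
distribution $\nu$ on their indices satisfy
\[
 \sum_j\nu_j\min v_j-\min u\ <\ \min_{y\in D}\Bigl(\sum_j\nu_jv_j(y)-u(y)\Bigr).
\]
Then $\F$ has a hiding gadget.
\end{lemma}

\begin{proof}
Let the two sides differ by $2\eta$. Add a constant to each $v_j$ so that
$\min v_j=\min u-\eta$. The pairs remain in $B_e$, and now
$\sum_j\nu_jv_j\ge u+\eta$. Repeat the $v_j$ in proportion to their weights.
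\qed
\end{proof}

\section{Moves and plans}

In this section $\F$ has no hiding gadget. We fix an arc $e=(p,q)$ and write
$B$ and $N$ for $B_e$ and $N_e$. Our goal is the following substitute for
Edmonds' greedy algorithm~\cite{Edm}.

\begin{proposition}\label{sample}
There is a randomized algorithm with the following behaviour. Its input is
an oracle for an $n$-ary $f\in\F$ with $|f|\le1$, a point $w\in S^n$,
rational distributions $\mu_i\in\Delta(N(w_i))$, and an integer $R\ge1$. In
time polynomial in $n$, $R$ and the bit sizes involved, it returns a point
$y\in D^n$ and a separable function $g$ with all $|g_i|=O(1)$, such that
\begin{enumerate}
\item $\E\,g(x)\le f(x)$ for every $x\in\prod_iN(w_i)$, and
\item $\E\,g(\mu)\ge\E f(y)-7|D|\,n/R$.
\end{enumerate}
\end{proposition}

The algorithm walks a known point through $D^n$, one coordinate at a time.
In the analysis an unknown point $x$ is dragged along, always staying in the
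neighbourhood of the known one, until the two coincide. At each step the
decrease of $f$ at the unknown point is bounded from below using values of
$f$ next to the known point.

\subsection{Moves}

A \emph{move} is a family $(\kappa_\sigma,\gamma_\sigma)_{\sigma\in S}$ of
rational vectors $\kappa_\sigma\in\Delta(D)$ and $\gamma_\sigma\in\R^D$ such
that
\begin{equation}\label{move}
 v(\sigma)\ \ge\ v(\kappa_\sigma)+u(\gamma_\sigma)
 \qquad\text{for all }(u,v)\in B\text{ and }\sigma\in S.
\end{equation}

\begin{lemma}\label{insert}
For each $c\in S$ there is a move such that $\kappa_\sigma\in\Delta(N(c))$
for all $\sigma$, and $u(\gamma_\sigma)\ge0$ for all $\sigma$ whenever $c$
minimizes $u$.
\end{lemma}

\begin{proof}
Fix $\sigma$. Suppose that a rational pair $(u,v)\in B$ satisfies
$u(y)\ge u(c)$ for all $y\in D$ and $v(a)\ge u(c)$ for all $a\in N(c)$. We
claim that $v(\sigma)\ge u(c)$.

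Realize the pair by a binary $b\in\F$, and add a unary function of the first
variable so that $b$ is large when that variable lies in
$S\setminus\{p,q\}$. If $v(\sigma)<u(c)$, then $(p,c)$ does not minimize
$b$. Lemma~\ref{descent} gives $(z,a)\in S^2$ with $b(z,a)<u(c)$ such that
$\{(p,c),(z,a)\}=\Arg(h)$ for some $h\in\F$. Necessarily $z=q$. Thus
$a\in N(c)$ and $v(a)<u(c)$, a contradiction.

By the claim and Farkas' lemma, there are non-negative rationals
$\kappa_\sigma(a)$ and $\lambda(y)$ such that, on $B$,
\[
 v(\sigma)-u(c)\ \ge\ \sum_{a\in N(c)}\kappa_\sigma(a)\bigl(v(a)-u(c)\bigr)
 +\sum_{y\in D}\lambda(y)\bigl(u(y)-u(c)\bigr).
\]
The pairs $(0,1)$ and $(0,-1)$ show that $\sum_a\kappa_\sigma(a)=1$. Take
$\gamma_\sigma=\sum_y\lambda(y)(\delta_y-\delta_c)$. \qed
\end{proof}

We fix one such move for each $c\in S$ and call it the \emph{move to $c$}. A
move is \emph{terminal} if all its $\kappa_\sigma$ equal one distribution
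$\alpha$. The next lemma is the only place where the absence of a gadget is
used.

\begin{lemma}\label{terminal}
There is a finite set $\mathcal T$ of terminal moves such that, for all
$u\in U$ and $\nu\in\Delta(S)$, some move in $\mathcal T$ satisfies
\begin{equation}\label{term}
 u(\alpha)+\sum_\sigma\nu(\sigma)u(\gamma_\sigma)\ \ge\ \min u.
\end{equation}
\end{lemma}

\begin{proof}
The real solutions $(\alpha,(\gamma_\sigma))$ of~\eqref{move}, with
$\kappa_\sigma=\alpha\in\Delta(D)$, form a rational polyhedron $P$. First
let $u$ and $\nu$ be rational, with $\nu$ of full support, and suppose that
no point of $P$ satisfies~\eqref{term}. By Farkas' lemma there are rational
pairs $(u'_\sigma,v'_\sigma)\in B$ and a rational $\lambda\ge0$ such that
\[
 \sum_\sigma\bigl(v'_\sigma(\sigma)-v'_\sigma(\alpha)-u'_\sigma(\gamma_\sigma)\bigr)
 +\lambda\Bigl(u(\alpha)+\sum_\sigma\nu(\sigma)u(\gamma_\sigma)-\min u\Bigr)<0
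\]
for all $\alpha\in\Delta(D)$ and all vectors $\gamma_\sigma$. As the
$\gamma_\sigma$ are unrestricted, $u'_\sigma=\lambda\nu(\sigma)u$. Put
$v_\sigma=v'_\sigma/\nu(\sigma)$. Then $(\lambda u,v_\sigma)\in B$ and, for
every $y\in D$,
\[
 \sum_\sigma\nu(\sigma)v_\sigma(\sigma)-\min(\lambda u)
 \ <\ \sum_\sigma\nu(\sigma)v_\sigma(y)-\lambda u(y).
\]
Lemma~\ref{weak} gives a hiding gadget, a contradiction.

Write $P$ as the convex hull of a finite rational set $\mathcal T$ plus a
cone. Since $(u,u)\in B$, the left side of~\eqref{term} is at most $u(\nu)$
on $P$. Its maximum over $P$ is therefore attained in $\mathcal T$. This
proves the lemma for a dense set of pairs $(u,\nu)$, and the rest follows by
continuity because $\mathcal T$ is finite. \qed
\end{proof}

\subsection{Plans}

We first consider a single coordinate. Fix $c_0\in S$ and
$\mu\in\Delta(N(c_0))$, and let $T=R^2$. A \emph{plan} consists of distinct
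elements $c_1,\dots,c_m\in S$, a terminal move from $\mathcal T$, and
integer times
\[
 0=s_1\le\dots\le s_m\le s_{m+1}=T.
\]
Its $j$-th move is the move to $c_j$ for $j\le m$, and the terminal move for
$j=m+1$. There are $R^{O(1)}$ plans.

Start with a value $\sigma=x\in S$ and apply the moves in order, each time
replacing $\sigma$ by a sample from $\kappa_\sigma$. Let $\varphi_j(x)$ be
the expectation of the vector $\gamma_\sigma$ used in the $j$-th move, and
let $\varphi_j(\mu)$ be its average over $x\sim\mu$. Put
\[
 d_j=\delta_{c_j}-\delta_{c_{j-1}}\quad(j\le m),\qquad
 d_{m+1}=\alpha-\delta_{c_m}.
\]
A \emph{profile} is a sequence $\bar u_0,\dots,\bar u_T\in U$ with
$\|\bar u_s\|_\infty\le1$ and $\|\bar u_{s+1}-\bar u_s\|_\infty\le2/R$. The
\emph{payoff} of a plan against a profile is
\[
 \sum_{j=1}^{m+1}\bar u_{s_j}\Bigl(\varphi_j(\mu)+\frac{s_j}{T}\,d_j\Bigr).
\]

\begin{lemma}\label{game}
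There is a distribution on plans whose expected payoff against every profile
is at least $-4|D|/R$. For rational $\mu$ it can be computed in time
polynomial in $R$ and the size of $\mu$.
\end{lemma}

\begin{proof}
The profiles form a polytope with a description of polynomial size, and the
payoff is linear in the profile. So an optimal distribution can be found by
linear programming. By the minimax theorem it suffices to find a good plan
against each fixed profile.

Choose a minimizer $a_s\in S$ of each $\bar u_s$, and erase the loops from
the sequence $a_0,\dots,a_T$ as follows. Set $c_1=a_0$ and $s_1=0$. Given
$c_j$, let $s$ be the last index with $a_s=c_j$. If $s=T$, stop and set
$m=j$. Otherwise set $c_{j+1}=a_{s+1}$ and $s_{j+1}=s+1$. The elements $c_j$
are distinct.

For $j\le m$ the element $c_j$ minimizes $\bar u_{s_j}$, so
$\bar u_{s_j}(\varphi_j(\mu))\ge0$ by Lemma~\ref{insert}. The term with
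$d_1$ vanishes because $s_1=0$. For $2\le j\le m$ the element $c_{j-1}$
minimizes $\bar u_{s_j-1}$, so $\bar u_{s_j}(d_j)\ge-4/R$.

Finally, $c_m$ minimizes $\bar u_T$. Apply Lemma~\ref{terminal} to
$\bar u_T$ and to the distribution of $\sigma$ after the first $m$ moves. It
gives a terminal move with $\bar u_T(\varphi_{m+1}(\mu)+d_{m+1})\ge0$. \qed
\end{proof}

\begin{proof}
(of Proposition~\ref{sample})
Independently for each coordinate $i$, draw
\begin{itemize}
\item a plan from Lemma~\ref{game}, with $c_0=w_i$ and $\mu=\mu_i$,
\item a delay $\xi_i$ uniformly from $\{1,\dots,R\}$, and
\item an element $a_i$ from the distribution $\alpha$ of the terminal move
of the plan.
\end{itemize}
Schedule the $j$-th move of coordinate $i$ in slot $s_j+\xi_i$. Order all
moves by slot, then by $i$, then by $j$, and number them $1,\dots,K$.

Put $y^0=w$. The $k$-th move acts on a coordinate $i(k)$. It produces $y^k$
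from $y^{k-1}$ by setting this coordinate to $c_j$, or to $a_{i(k)}$ if the
move is terminal. Let $u_k\in U$ be obtained from $f$ by fixing all other
coordinates as in $y^{k-1}$. Write $\varphi^k$ for the map $\varphi_j$
belonging to this move. The algorithm returns the point $y^k$ of least value
and the function
\[
 g(x)=f(y^K)+\sum_{k=1}^Ku_k\bigl(\varphi^k(x_{i(k)})\bigr).
\]
Each coordinate makes at most $|D|+1$ moves, taken from a fixed finite set.
Hence $|g_i|=O(1)$, and $O(n)$ queries are made.

To prove item 1, condition on the plans and delays, and define random points
$X^0=x,X^1,\dots,X^K$. Consider the $k$-th move, and let $i=i(k)$ and
$\sigma=X^{k-1}_i$. If the move is terminal, replace $\sigma$ by $a_i$.
Otherwise replace it by a fresh sample from $\kappa_\sigma$. In both cases
the new value has distribution $\kappa_\sigma$ given the past. At all times
$X^k_l\in N(y^k_l)$ for every $l$, and $X^K=y^K$. By Lemma~\ref{slices}
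and~\eqref{move},
\[
 f(X^{k-1})\ \ge\ \E\bigl[f(X^k)\mid\text{past}\bigr]+u_k(\gamma_\sigma).
\]
Here $\sigma$ depends only on the fresh samples of coordinate $i$, whereas
$u_k$ depends only on the elements $a_l$ with $l\ne i$. Thus
$\E\,u_k(\gamma_\sigma)=\E\,u_k(\varphi^k(x_i))$. Taking expectations and
summing over $k$ gives $f(x)\ge\E\,g(x)$.

To prove item 2, let $t_k$ be the slot of the $k$-th move divided by $T+R$,
and put $t_0=0$ and $t_{K+1}=1$. Summation by parts gives
\[
 g(\mu)=\sum_{k=0}^K(t_{k+1}-t_k)f(y^k)+\sum_{i=1}^n\Pi_i,
\]
where
\[
 \Pi_i=\sum_{k:\,i(k)=i}
 u_k\Bigl(\varphi^k(\mu_i)+t_k\bigl(\delta_{y^k_i}-\delta_{y^{k-1}_i}\bigr)\Bigr).
\]
The first sum is a convex combination of the values $f(y^k)$, so it is at
least $f(y)$.

Fix $i$. The unary function that a move of coordinate $i$ would meet in slot
$\tau$ is determined by the random choices of the other coordinates. Let
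$u^\tau\in U$ be its expectation. Since $|f|\le1$, the moving averages
\[
 \bar u_s=\frac1R\sum_{\xi=1}^Ru^{s+\xi}\qquad(0\le s\le T)
\]
form a profile, which does not depend on the choices of coordinate $i$. By
independence,
\[
 \E\,\Pi_i=\E\sum_{j=1}^{m+1}u^{s_j+\xi_i}
 \Bigl(\varphi_j(\mu_i)+\frac{s_j+\xi_i}{T+R}\,d_j\Bigr).
\]
The last fraction differs from $s_j/T$ by at most $1/R$. Replacing it by
$s_j/T$ changes each term by at most $2/R$, and turns the right side into
the expected payoff against the profile $\bar u$. By Lemma~\ref{game},
\[
 \E\,\Pi_i\ \ge\ -\frac{4|D|+2(|D|+1)}{R}\ \ge\ -\frac{7|D|}{R}.
\]
Summing over $i$ proves item 2. \qed
\end{proof}

\section{Dichotomy theorem}

\begin{theorem}\label{main}
Let $\F$ be a closed polyhedral language.
\begin{enumerate}
\item Suppose that $\F$ has a hiding gadget. Then there is $c>0$ such that,
for all large $n$, some distribution on integer-valued $n$-ary $f\in\F$ with
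$|f|=O(n)$ has the following property. Every randomized algorithm making at
most $e^{cn}$ queries returns, with probability at least $1-e^{-cn}$, a
point of value at least $\min f+cn$. Moreover, if such functions are given
by Boolean circuits, finding a point of value below $\min f+cn$ is NP-hard
under randomized reductions.
\item Suppose that $\F$ has no hiding gadget. Then there is a randomized
algorithm which, given $\varepsilon>0$ and an oracle for an integer-valued
$n$-ary $f\in\F$ with $|f|\le M$, returns a point $y$ with
$\E f(y)\le\min f+\varepsilon M$ in time polynomial in $n$, $1/\varepsilon$
and $\log M$. In particular, a minimizer can be found with probability at
least $2/3$ in time polynomial in $n$ and $M$.
\end{enumerate}
\end{theorem}

The lower bound plants a random solution that no fixed query is likely to
detect, a method familiar from submodular maximization~\cite{FMV}. The
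passage to circuits follows Dobzinski and Vondr\'ak~\cite{DV} and uses the
following codes.

\begin{theorem}[Guruswami and Sudan~\cite{GS}]\label{codes}
Fix a prime power $k$ and $\gamma>0$. Strings of $\ell$ bits can be encoded
in polynomial time as words in $\{1,\dots,k\}^n$, with $n$ polynomial in
$\ell$, so that all strings whose codewords agree with a given word in at
least $(1/k+\gamma)n$ positions can be listed in polynomial time.
\end{theorem}

\begin{proof}
(of Theorem~\ref{main}, part 1)
Take a gadget on an arc $(p,q)$. Its inequalities are strict, so after
repeating the $v_j$ almost equally often we may assume that $k$ is a power
of two. After scaling, $u$ and the $v_j$ are integer-valued, and for some
$\eta>0$,
\[
 \min v_j\le\min u-\eta,\qquad \frac1k\sum_jv_j\ge u+\eta.
\]
Realize $(u,v_j)$ by a binary $b_j\in\F$ such that $b_j(z,y)>u(y)$ for
$z\in S\setminus\{p,q\}$. Put $f_0(y)=\sum_iu(y_i)$. For
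$J\in\{1,\dots,k\}^n$ the function
\begin{equation}\label{hard}
 f_J(y)=\min_z\sum_{i=1}^nb_{J_i}(z,y_i)
 =\min\Bigl\{f_0(y),\ \sum_{i=1}^nv_{J_i}(y_i)\Bigr\}
\end{equation}
belongs to $\F$, and $\min f_J\le\min f_0-\eta n$.

Choose $J$ uniformly. By Hoeffding's inequality there is $c'>0$ such that
$\Pr[f_J(y)\ne f_0(y)]\le e^{-c'n}$ for every fixed $y$. Fix the random bits
of an algorithm making at most $Q$ queries, and run it on $f_0$. With
probability at least $1-(Q+1)e^{-c'n}$, the function $f_J$ agrees with $f_0$
on all queries and on the output of this run. The run on $f_J$ is then the
same, and its output has value at least $\min f_0\ge\min f_J+\eta n$. Any
$c<\min\{c'/2,\eta\}$ works.

For circuits, we reduce from satisfiability of formulas with at most one
satisfying assignment, which is NP-hard under randomized
reductions~\cite{VV}. Let $f=f_0$ if the formula is unsatisfiable. Otherwise
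let $f=f_J$, where $J$ is the codeword of the satisfying assignment. A point
of value below $\min f+cn$ distinguishes the two cases, so it remains to
evaluate $f$ in polynomial time from the formula.

Suppose that $f_J(y)<f_0(y)$. Let $P(a,j)$ be the fraction of positions with
$y_i=a$ and $J_i=j$, and let $P(a)=\sum_jP(a,j)$. Then
\[
 \sum_{a,j}\bigl(P(a,j)-P(a)/k\bigr)v_j(a)<-\eta.
\]
The coefficients in this sum add up to zero. Hence
$P(a,j)\ge P(a)/k+\gamma$ for some $a$ and $j$, where $\gamma>0$ depends
only on the gadget. Consider the word that equals $j$ where $y_i=a$ and
equals $j'$ elsewhere. For some $j'$ it agrees with $J$ in at least
$(1/k+\gamma)n$ positions. So, given $y$, we apply Theorem~\ref{codes} to
the $|D|k^2$ words of this form and test the listed assignments. If one
satisfies the formula, we know $J$ and compute $f_J(y)$. If none does, then
$f(y)=f_0(y)$. \qed
\end{proof}

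\begin{proof}
(of Theorem~\ref{main}, part 2)
Divide $f$ by $M$. We keep a point $w\in S^n$ and improve it in phases.

For each arc $e$, a phase runs $R^2$ rounds of projected online gradient
descent on the polytope $\prod_i\Delta(N_e(w_i))$. In round $l$ the current
point $\mu^l$ is passed to Proposition~\ref{sample}, which returns a point
$y^l$ and the loss function $g^l$. The diameter of the polytope and the
norms of the gradients are $O(\sqrt n)$. For any sequence of linear losses,
the regret of gradient descent is at most a constant times the product of
these two bounds and the square root of the number of rounds~\cite{Zin}.
Hence, for every $x\in\prod_iN_e(w_i)$,
\[
 \frac1{R^2}\sum_lg^l(\mu^l)\ \le\ \frac1{R^2}\sum_lg^l(x)+O(n/R).
\]
Apply both items of Proposition~\ref{sample} in each round, conditionally on
the earlier rounds. This gives
\[
 \E\min_lf(y^l)\ \le\ f(x)+O(n/R).
\]

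At the end of the phase take the best point among $w$ and all points found.
Move it into $S^n$ without increasing $f$, one coordinate at a time, and
call the result $w'$. By Lemma~\ref{descent},
\[
 \E f(w')-\min f\ \le\ \Bigl(1-\frac1{C_0n}\Bigr)\bigl(f(w)-\min f\bigr)+O(n/R).
\]
With a suitable $R=O(n^2/\varepsilon)$, the expected error is at most
$\varepsilon$ after $O(n\log(2/\varepsilon))$ phases.

The coefficients of all the $g^l$ have a common denominator of size $O(M)$,
and each projection onto a simplex adds $O(1)$ bits. So all numbers have
polynomial size. The rational distributions can be sampled with fair coins
up to an exponentially small error. For the last statement take
$\varepsilon=1/(3M)$ and use Markov's inequality. \qed
\end{proof}

\subsection{Core languages}

We now return to the setting of~\cite{KO}, where variables cannot be fixed.
The \emph{oracle problem} for a finite language $\G$ has as input two unary
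numbers $n,m$ and an oracle for the $n$-ary function expressed by an unknown
instance over $\G$ with at most $m$ constraints. The task is to minimize
that function.

\begin{theorem}\label{cores}
Let $\G$ be a finite core finite-valued language. If $[\G]$ has a hiding
gadget, the oracle problem for $\G$ requires $2^{\Omega(m)}$ queries, and
its version for circuits is NP-hard under randomized reductions. Otherwise
the oracle problem is solvable in randomized polynomial time.

If $\Pol^+(\G)$ has no Taylor operation, then $[\G]$ has a hiding gadget.
The converse is false.
\end{theorem}

Note that $S=D$ for $[\G]$. Indeed, take the function from
Proposition~\ref{KO} and fix $t_d=d$ for all $d\ne a$. The result has $a$ as
its only minimizer. We need one more lemma.

\begin{lemma}\label{cut}
If $\G$ is a finite core and $[\G]$ contains a binary function $h$ with
$\Arg(h)=\{(p,q),(q,p)\}$ for some $p\ne q$, then $[\G]$ has a hiding
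gadget.
\end{lemma}

\begin{proof}
We may assume that $\min h=0$. By projection, $(p,q)$ is an arc. The
function $h'(y,s)=\min_x(h(y,x)+h(x,s))$ is non-negative and vanishes
exactly at $(p,p)$ and $(q,q)$. On $\{p,q\}^2$, the functions $h$ and $h'$
lie on opposite sides of the hyperplane of separable functions, and all
rational separable functions are available. So every rational function on
$\{p,q\}^2$ extends to a member of $[\G]$.

Choose a rational $\eta$ with $0<\eta<h'(q,p)$ that differs from all the
numbers $h'(y,p)-h'(y,q)$. Choose a unary $\theta\in[\G]$ with
$\theta(p)=0$, $\theta(q)=-\eta$ and $\theta\ge0$ elsewhere. For $y\in D$
and $s\in\{p,q\}$ put
\[
 \lambda(y,s)=h'(y,s)+\theta(y)-\theta(s),\qquad u(y)=\min_{s\in\{p,q\}}\lambda(y,s).
\]
The minimum is attained at a unique $s=\pi(y)$. We have $\pi(p)=p$,
$\pi(q)=q$ and $u(p)=u(q)=\min u=0$.

For $j\in\{p,q\}$ let $c_j(p,s)=0$, and let $c_j(q,s)$ be $-\varepsilon$ if
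$s=j$ and $\varepsilon$ otherwise. Extend $c_j$ to a member of $[\G]$. A
large unary penalty restricts $s$ to $\{p,q\}$, so
\[
 b_j(z,y)=\min_{s\in\{p,q\}}\bigl(\lambda(y,s)+c_j(z,s)\bigr)
\]
belongs to $[\G]$. We have $b_j(p,\cdot)=u$. For small $\varepsilon>0$, the
function $v_j=b_j(q,\cdot)$ equals $u-\varepsilon$ where $\pi(y)=j$ and
$u+\varepsilon$ elsewhere. Thus $\min v_j=-\varepsilon$ and
$(v_p+v_q)/2=u$, and Lemma~\ref{weak} applies. \qed
\end{proof}

\begin{proof}
(of Theorem~\ref{cores})
After a fixed scaling, a function expressed with $m$ constraints is
integer-valued and bounded by $O(m)$. So Lemma~\ref{poly} and part 2 of
Theorem~\ref{main} give the algorithm.

Suppose that there is a gadget. Up to scaling and an additive constant, each
function $f$ in the proof of part 1 is expressed by an instance with $O(n)$
constraints in which some variables are fixed. Replace every occurrence of a
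fixed value $d$ by a new variable $t_d$. Add $Cn$ copies of the instance
from Proposition~\ref{KO} on these variables. If the constant $C$ is large,
every optimal extension has $t_d=g(d)$ for some $g\in G$. Since $G$
preserves all cost functions, the new instance expresses
\[
 F(y)=\min_{g\in G}f(g^{-1}(y))
\]
up to scaling and a constant. It has $O(n)$ constraints and no fixed
variables. A value of $F$ is computed from $|G|$ values of $f$, and a good
point for $F$ yields an equally good point for $f$. So both lower bounds
carry over.

If $\Pol^+(\G)$ contains a commutative binary operation $g$, then
$x\mapsto g(x,x)$ lies in $G$. Composing $g$ with the inverse of this
permutation gives an idempotent commutative operation in $\Pol^+(\G)$, which
is Taylor. Hence, if there is no Taylor operation, Theorem~\ref{TZ} and
Lemma~\ref{cut} give a gadget. Example~\ref{example} below shows that the
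converse fails. \qed
\end{proof}

\subsection{$k$-submodular languages}

Let $D=\{0,1,\dots,k\}$ with $k\ge2$. Two elements \emph{conflict} if they
are distinct and both non-zero. If $a$ and $b$ conflict, put
$a\sqcap b=a\sqcup b=a\triangleleft b=0$. Otherwise put
$a\sqcap b=\min(a,b)$, $a\sqcup b=\max(a,b)$ and $a\triangleleft b=a$. For a
rational $r\in(0,1]$, let $\F_{k,r}$ consist of the functions that satisfy
\begin{equation}\label{ksub}
 f(x)+rf(x')\ \ge\ rf(x\sqcap x')+rf(x\sqcup x')+(1-r)f(x\triangleleft x')
\end{equation}
for all $x,x'$. This language is defined by one idempotent weighting, so it
is closed and polyhedral. The members of $\F_{k,1}$ are the
\emph{$k$-submodular} functions.

\begin{proposition}\label{threshold}
The language $\F_{k,r}$ has a hiding gadget if and only if $r(k-1)>1$.
\end{proposition}

\begin{proof}
A unary $u$ with $u(0)=0$ belongs to $\F_{k,r}$ exactly when
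$u(a)+ru(b)\ge0$ for all conflicting $a,b$. It follows that $S=D$, and that
the arcs are the pairs $(0,a)$ and $(a,0)$ with $a\ne0$.

Suppose that $r(k-1)>1$, and choose a rational $\tau$ with
$(1+r)/k<\tau<r$. Writing $[\,\cdot\,]$ for indicators, put
\[
 b_j(z,y)=[y\ne0]+\frac{1+r}{r}\,[z\notin\{0,1\}]+\tau[z=1]-(1+r)\chi_j(z,y)
\]
for $1\le j\le k$, where $\chi_j$ is the indicator of the point $(1,j)$.

To check~\eqref{ksub}, call its left side minus its right side the
\emph{defect}. The three unary terms have non-negative defects. If $x$ and
$x'$ conflict in some coordinate, then one of the first two terms has defect
at least $1+r$, while $\chi_j$ has defect at most $1$. If there is no
conflict, then $x\triangleleft x'=x$ and $\chi_j$ has defect at most $0$. So
$b_j\in\F_{k,r}$.

On the arc $(0,1)$ we obtain $u(y)=[y\ne0]$ and
$v_j(y)=u(y)+\tau-(1+r)[y=j]$. Then $\min v_j=\tau-r<0=\min u$, and the
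average of the $v_j$ exceeds $u$ everywhere by at least $\tau-(1+r)/k>0$.
This is a gadget.

Now suppose that $r(k-1)\le1$ and that the pairs $(u,v_j)$ form a gadget.
Subtract a constant from all these functions so that $u(0)=0$. Let $\bar v$
be the average of the $v_j$, let $\sigma_j$ minimize $v_j$, and let $\nu$ be
the empirical distribution of the $\sigma_j$. We show that the average of
the numbers $v_j(\sigma_j)$ exceeds $\min u$, which is a contradiction.

If the arc is $(a,0)$, then~\eqref{ksub} gives $v_j(y)-v_j(0)\ge u(y)$ for
all $y$. The average is then at least $\bar v(0)+\min u>\min u$.

If the arc is $(0,a)$, then~\eqref{ksub} gives $v_j(y)-v_j(0)\le u(y)$ for
all $y$. Choose $b\ne0$ with $\nu(b)$ largest. We have
$v_j(0)\ge v_j(b)-u(b)$, and for $y\notin\{0,b\}$,
\[
 v_j(y)\ \ge\ v_j(0)-r\bigl(v_j(b)-v_j(0)\bigr)\ \ge\ v_j(b)-(1+r)u(b).
\]
So the average is at least $\bar v(b)-u(b)+\theta u(b)$, where
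$\theta=\nu(b)-r\sum_{y\notin\{0,b\}}\nu(y)$. The choice of $b$ and the
bound on $r$ give $0\le\theta\le1$. Hence $\theta u(b)\ge\min u$, while
$\bar v(b)>u(b)$. \qed
\end{proof}

\begin{corollary}
For every $k\ge3$, minimizing a $k$-submodular function of $n$ variables
requires $2^{\Omega(n)}$ value queries, even for randomized algorithms.
\end{corollary}

For $k=3$ and $\tau=4/5$ the hard functions~\eqref{hard} are simply
\[
 f_J(y)=|\{i:y_i\ne0\}|+\min\bigl\{0,\ 4n/5-2\,|\{i:y_i=J_i\}|\bigr\}.
\]
Proposition~\ref{threshold} also shows that the numerical weights matter.
The weightings defining $\F_{3,1/2}$ and $\F_{3,2/3}$ have the same support,
but the two languages fall on different sides of Theorem~\ref{main}.

\begin{example}\label{example}
Let $k=3$ and $r=1$. Let $\G\subseteq\F_{3,1}$ consist of $b_1,b_2,b_3$, the
four functions $u_a$, and the function $[z\notin\{0,1\}]$. A unary operation
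in $\Pol^+(\G)$ fixes the unique minimizer of each $u_a$, so $\G$ is a core.
Its positive clone contains the Taylor operation $\sqcap$, and $[\G]$ has a
hiding gadget.
\end{example}

\subsection{Lattices}

Let $L$ be a finite lattice with least element $0$ and greatest element
$1\ne0$. A function on $L^n$ is \emph{submodular} if
$f(x)+f(x')\ge f(x\wedge x')+f(x\vee x')$ for all $x,x'$. For these
functions the random plans of Section~4 can be replaced by a single chain,
and all errors disappear. Chains are also the basis of the algorithm for
modular lattices in~\cite{Mod}.

\begin{theorem}\label{lattice}
For every finite lattice $L$ there is a deterministic algorithm that
minimizes an integer-valued submodular function $f$ on $L^n$ with
$|f|\le M$, given by an oracle, in time polynomial in $n$ and $\log M$.
\end{theorem}

We use the following consequence of Ky Fan's inequality.

\begin{theorem}[{\cite[Theorem 3.2.1]{AF}}]\label{fan}
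Let $K\subseteq\R^d$ be non-empty, compact and convex, and let $Z$ be a
bounded set-valued map on $K$ with closed graph and convex values. Suppose
that for every $p\in K$ there are $z\in Z(p)$ and $\eta>0$ with
$p+\eta z\in K$. Then $0\in Z(p)$ for some $p\in K$.
\end{theorem}

Below, every chain in $L$ contains $0$ and $1$. For a chain
$C=\{c_0<\dots<c_m\}$, elements $a<b$ of $C$, and $\sigma\in L$, put
\[
 \psi_C^{a,b}(\sigma)=\sum_{l:\ a<c_l\le b}
 \bigl(\delta_{(\sigma\vee c_{l-1})\wedge c_l}-\delta_{c_{l-1}}\bigr).
\]
This vector has total mass zero and is supported in the interval $[a,b]$. We
extend $\psi_C^{a,b}$ linearly to distributions. Let $\mathcal R$ be the set
of vectors $\delta_a+\delta_b-\delta_{a\wedge b}-\delta_{a\vee b}$ with
$a,b$ incomparable.

\begin{lemma}\label{chain}
For every $\mu\in\Delta(L)$ there are a chain $A$, a distribution
$p\in\Delta(A)$ and a distribution $\lambda$ on the chains containing $A$
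such that
\begin{equation}\label{balance}
 \delta_0+\sum_C\lambda(C)\,\psi_C^{0,1}(\mu)-p
\end{equation}
is a non-negative combination of vectors in $\mathcal R$. For rational $\mu$
they can be found in polynomial time.
\end{lemma}

\begin{proof}
For $p\in\Delta(L)$, let $Z(p)$ be the convex hull of $-\mathcal R$ and of
the vectors $\delta_0+\psi_C^{0,1}(\mu)-p$ for all chains
$C\supseteq\supp p$. If $p'$ is close to $p$, then
$\supp p'\supseteq\supp p$. Hence $Z$ has a closed graph.

If $\supp p$ contains incomparable elements, the corresponding member of
$-\mathcal R$ is negative only on $\supp p$. Otherwise take
$C=\supp p\cup\{0,1\}$. Then $\delta_0+\psi_C^{0,1}(\mu)-p$ can be negative
only on $\supp p$. All these vectors have total mass zero, so
Theorem~\ref{fan} gives $p$ with $0\in Z(p)$.

The function $a\mapsto-|\{b:b\le a\}|^2$ takes a positive value on every
vector in $\mathcal R$, by strict convexity of the square. So $0$ is not in
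the convex hull of $-\mathcal R$, and the chains have positive total weight
in the representation of $0$. Thus $A=\supp p\cup\{0,1\}$ is a chain.
Dividing by that total weight gives $\lambda$. For each of the finitely many
choices of $A$, the condition is a linear program of constant size. \qed
\end{proof}

\begin{lemma}\label{minorant}
Given a rational $\mu\in\Delta(L)^n$, one can compute in polynomial time a
point $y\in L^n$ and a separable $g$, with all $|g_i|=O(M)$, such that
$g\le f$ on $L^n$ and $g(\mu)\ge f(y)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{chain} to each $\mu_i$. If the resulting chain is
$a_0<\dots<a_m$, then coordinate $i$ makes $m$ steps. Its $j$-th step goes
from $a_{j-1}$ to $a_j$, and we associate with it
\[
 t_j=p(\{a_0,\dots,a_{j-1}\})\qquad\text{and}\qquad
 \psi_j=\sum_C\lambda(C)\,\psi_C^{a_{j-1},a_j}.
\]
Sort the steps of all coordinates by their times $t_j$, keeping the order
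within each coordinate. This gives a chain $y^0<\dots<y^K$ from the bottom
to the top of $L^n$. Let $i(k)$, $t^k$ and $\psi^k$ be the coordinate, time
and map of the $k$-th step. Let $u^k$ be obtained from $f$ by fixing the
coordinates other than $i(k)$ as in $y^k$. Put
\[
 g(x)=f(y^0)+\sum_{k=1}^Ku^k\bigl(\psi^k(x_{i(k)})\bigr).
\]

For any chain $z^0<\dots<z^l$ from the bottom to the top of $L^n$,
submodularity gives
\[
 f(x\vee z^{h-1})-f(x\vee z^h)\ \ge\ f\bigl((x\vee z^{h-1})\wedge z^h\bigr)-f(z^h).
\]
Summing over $h$ we obtain
\[
 f(x)\ \ge\ f(z^0)+\sum_{h=1}^l
 \Bigl(f\bigl((x\vee z^{h-1})\wedge z^h\bigr)-f(z^{h-1})\Bigr).
\]
Draw a chain $C$ from $\lambda$ in every coordinate, and use these chains to
subdivide the steps of $y^0<\dots<y^K$. The last inequality for the
subdivided chain, averaged over the choices, says that $f(x)\ge g(x)$.

Now fix a coordinate $i$, and let $u_1,\dots,u_m$ be the functions $u^k$ of
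its steps. They have the form $u_j=f(z_j,\cdot)$ with $z_1\le\dots\le z_m$,
so each difference $u_{j+1}-u_j$ is non-increasing on $L$. Add constants to
the $u_j$ so that $u_{j+1}(a_j)=u_j(a_j)$, and let $u=\min_ju_j$. Then
$u_{j+1}\ge u_j$ below $a_j$ and $u_{j+1}\le u_j$ above $a_j$. Hence $u=u_j$
on $[a_{j-1},a_j]$. The function $u$ is submodular, because for all $j,l$
and all $a,b\in L$,
\[
 u_j(a)+u_l(b)\ \ge\ u_{\min(j,l)}(a\wedge b)+u_{\max(j,l)}(a\vee b).
\]
The vector $\psi_j(\mu_i)-(1-t_j)(\delta_{a_j}-\delta_{a_{j-1}})$ has mass
zero and is supported in $[a_{j-1},a_j]$. The sum of these vectors over $j$
is~\eqref{balance}, on which $u$ is non-negative. Therefore
\[
 \sum_ju_j(\psi_j(\mu_i))\ \ge\ \sum_j(1-t_j)\bigl(u_j(a_j)-u_j(a_{j-1})\bigr),
\]
and the added constants affect neither side.

Sum over the coordinates. With $t^0=0$ and $t^{K+1}=1$ we get
\[
 g(\mu)\ \ge\ f(y^0)+\sum_{k=1}^K(1-t^k)\bigl(f(y^k)-f(y^{k-1})\bigr)
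 =\sum_{k=0}^K(t^{k+1}-t^k)f(y^k).
\]
Take for $y$ the point $y^k$ of least value. \qed
\end{proof}

\begin{proof}
(of Theorem~\ref{lattice})
Run the central-cut ellipsoid method~\cite[Chapter 3]{GLS} in the affine
hull of $\Delta(L)^n$. If the centre $\mu$ lies outside $\Delta(L)^n$, cut
with a violated inequality. Otherwise compute $y$ and $g$ by
Lemma~\ref{minorant}, record $y$, and keep the half-space $\{g\le g(\mu)\}$.
If $g$ is constant, then $y$ is a minimizer and we stop.

Let $x^*$ minimize $f$. Let $Q$ be the set of points of $\Delta(L)^n$ within
distance $1/(CnM)$ of $(\delta_{x^*_i})_i$ in every entry. For a large
constant $C$, every $g$ that we compute is at most $f(x^*)+1/2$ on $Q$. As
long as no recorded point is optimal, $g(\mu)\ge f(y)\ge f(x^*)+1$, so every
cut keeps $Q$. After a number of steps polynomial in $n$ and $\log M$, the
ellipsoid has smaller volume than $Q$. By then a minimizer has been
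recorded, and we return the best recorded point. \qed
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} J.-P. Aubin and H. Frankowska.
\emph{Set-Valued Analysis}. Birkh\"auser, 1990.

\bibitem{BR} J. Brown-Cohen and P. Raghavendra.
Combinatorial optimization algorithms via polymorphisms.
arXiv:1501.01598, 2015.

\bibitem{Bul} A. Bulatov.
A dichotomy theorem for nonuniform CSPs. In \emph{FOCS}, 2017.

\bibitem{BJK} A. Bulatov, P. Jeavons, and A. Krokhin.
Classifying the complexity of constraints using finite algebras.
\emph{SIAM J. Comput.} 34(3), 2005.

\bibitem{CCCJZ} D. Cohen, M. Cooper, P. Creed, P. Jeavons, and S. \v{Z}ivn\'y.
An algebraic theory of complexity for discrete optimization.
\emph{SIAM J. Comput.} 42(5), 2013.

\bibitem{DV} S. Dobzinski and J. Vondr\'ak.
From query complexity to computational complexity. In \emph{STOC}, 2012.

\bibitem{Edm} J. Edmonds.
Submodular functions, matroids, and certain polyhedra.
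In \emph{Combinatorial Structures and Their Applications}, 1970.

\bibitem{FMV} U. Feige, V. Mirrokni, and J. Vondr\'ak.
Maximizing non-monotone submodular functions.
\emph{SIAM J. Comput.} 40(4), 2011.

\bibitem{FI} S. Fujishige and S. Iwata.
Bisubmodular function minimization.
\emph{SIAM J. Discrete Math.} 19(4), 2005.

\bibitem{FKMTT} S. Fujishige, T. Kir\'aly, K. Makino, K. Takazawa, and S. Tanigawa.
Minimizing submodular functions on diamonds via generalized fractional
matroid matchings. \emph{J. Combin. Theory Ser. B} 157, 2022.

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{GS} V. Guruswami and M. Sudan.
List decoding algorithms for certain concatenated codes. In \emph{STOC}, 2000.

\bibitem{HK} A. Huber and V. Kolmogorov.
Towards minimizing $k$-submodular functions.
In \emph{ISCO}, 2012. arXiv:1309.5469.

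\bibitem{Kol} V. Kolmogorov.
Submodularity on a tree: unifying $L^\natural$-convex and bisubmodular
functions. In \emph{MFCS}, 2011.

\bibitem{KKR} V. Kolmogorov, A. Krokhin, and M. Rol\'inek.
The complexity of general-valued CSPs.
\emph{SIAM J. Comput.} 46(3), 2017.

\bibitem{KTZ} V. Kolmogorov, J. Thapper, and S. \v{Z}ivn\'y.
The power of linear programming for general-valued CSPs.
\emph{SIAM J. Comput.} 44(1), 2015.

\bibitem{KO} M. Kozik and J. Ochremiak.
Algebraic properties of valued constraint satisfaction problem.
In \emph{ICALP}, 2015. Full version on arXiv, 2014.

\bibitem{KL} A. Krokhin and B. Larose.
Maximizing supermodular functions on product lattices, with application to
maximum constraint satisfaction. \emph{SIAM J. Discrete Math.} 22(1), 2008.

\bibitem{Kui} F. Kuivinen.
On the complexity of submodular function minimisation on diamonds.
\emph{Discrete Optim.} 8(3), 2011.

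\bibitem{Mod}
A polynomial time algorithm for minimizing submodular functions on modular
lattices. Preprint, arXiv:2612.47210.

\bibitem{TZ} J. Thapper and S. \v{Z}ivn\'y.
The complexity of finite-valued CSPs.
\emph{J. ACM} 63(4), 2016.

\bibitem{VV} L. Valiant and V. Vazirani.
NP is as easy as detecting unique solutions.
\emph{Theoret. Comput. Sci.} 47, 1986.

\bibitem{Zhuk} D. Zhuk.
A proof of the CSP dichotomy conjecture. \emph{J. ACM} 67(5), 2020.

\bibitem{Zin} M. Zinkevich.
Online convex programming and generalized infinitesimal gradient ascent.
In \emph{ICML}, 2003.

\end{thebibliography}

\end{document}
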